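\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pa}{\mathrm{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\sign}{sign}

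\title{Polynomial-time estimation of Hidden Markov Models\\ indexed by binary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the law of a hidden Markov model indexed by the binary tree can be estimated in polynomial time. The hidden state space is arbitrary, the observations take $A$ values, and the transition density lies between two positive constants of ratio at most $\kappa$. From one observed tree, the estimator reaches an expected Kullback--Leibler loss of $\eps$ per vertex in time polynomial in $A$, $\kappa$ and $1/\eps$. It needs no parametric model and no rank, identifiability or stationarity condition, and it works at every mixing rate. From independent trees, an upper bound on the density suffices, and the whole joint law is learned. For hidden Markov chains, the latter problem is at least as hard as learning parity with noise. The proof uses sibling subtrees to measure inner products between upward messages, and Newton steps to keep errors from growing along the tree.
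\end{abstract}

\section{Introduction}

A hidden Markov tree (HMT) is a pair of processes $(X,Y)$ indexed by the infinite rooted binary tree $T$. The hidden process $X$ takes values in a measurable space $\cX$. When a vertex has state $x$, its two children draw their states independently from $Q(x,\cdot)$. Given $X$, the observations $Y_u$ are independent, with laws $G(X_u,\cdot)$. In this article they take values in a finite alphabet $\cY$ of size $A\ge2$; see Remark~\ref{rem:continuous} for continuous observations. We write $T_n$ for the generations $0,\dots,n$ of $T$, and $P_n$ for the law of $Y_{T_n}$. We ask whether a model that fits the observations almost as well as the true one can be computed efficiently.

\subsection{Literature review}

HMTs were proposed by Crouse, Nowak and Baraniuk \cite{CNB} to model wavelet coefficients, and they are also used for cell lineages \cite{NSK}. They are usually fitted by the EM algorithm \cite{CNB,DGG}, which need not find a global maximum of the likelihood.

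The asymptotic theory of the maximum likelihood estimator (MLE) for hidden Markov chains was developed in \cite{BP,BRR,DMR}, and Weibel \cite{W} extended it to HMTs. He considers regular identifiable parametric models in which $Q$ has a density $q$ with respect to a probability measure $\lambda$, with
\begin{equation}\label{eq:doeblin}
0<\sigma^-\le q(x,z)\le\sigma^+<\infty\qquad\text{for all }x,z\in\cX.
\end{equation}
He proves that the MLE is strongly consistent, and that it is asymptotically normal when the mixing rate $\rho=1-\sigma^-/\sigma^+$ is below $1/2$. These results concern an exact global maximizer. They do not say how to find one.

For chains, there is a known obstruction to efficient estimation: learning a hidden Markov chain from samples is at least as hard as learning parity with noise \cite{KMRRSS,MR}. Polynomial-time algorithms for chains and latent trees exist when the transition and emission matrices have full rank and are well conditioned \cite{MR,HKZ,PSX,SLPX}, and for trees with two states \cite{CGG}. Such conditioning assumptions fail when there are more hidden states than letters. They also fail for kernels of infinite rank satisfying \eqref{eq:doeblin}, since these are compact operators.

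Another way around the obstruction is to give the learner stronger access to the model. Following Kakade, Krishnamurthy, Mahajan and Zhang \cite{KKMZ}, Liu and Moitra \cite{LM} showed that every finite hidden Markov chain can be learned in polynomial time if one may request samples conditioned on chosen prefixes. Golowich, Liu and Shetty \cite{GLS} treat models of low logit rank with queries. Tree tensor network states can be learned from quantum copies \cite{CMS}.

To our knowledge, no polynomial-time guarantee was known for general HMTs observed passively, even with finitely many hidden states.

\subsection{New contribution}

We show that \eqref{eq:doeblin} alone makes HMTs learnable in polynomial time. Running time counts arithmetic operations, square roots and comparisons of real numbers, and draws of uniform and Gaussian variables. The algorithms know nothing about $\cX$, $\lambda$, $Q$, $G$ or the initial law, except for the number $\kappa$ below. In the three statements that follow, $C$ is an absolute constant and $\eps\in(0,1]$. Expectations are over the data and the randomness of the algorithm.

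\begin{theo}[Estimation from a single tree]\label{thm:single}
Consider an HMT with an arbitrary initial law which satisfies \eqref{eq:doeblin}, and let $\kappa\ge\sigma^+/\sigma^-=1/(1-\rho)$. Assume that $|T_n|\ge(A\kappa/\eps)^C$. There is an algorithm which, from $Y_{T_n}$ and in time $(A\kappa/\eps)^C$, computes a description of probability measures $\hat P_r$ on $\cY^{T_r}$, $r\ge n$, such that
\[
\frac1{|T_r|}\,\E\bigl[\KL(P_r\,\|\,\hat P_r)\bigr]\le\eps\qquad\text{for all }r\ge n.
\]
One can evaluate $\hat P_r(y)$, and sample from $\hat P_r$, in time $(A\kappa/\eps)^C|T_r|$.
\end{theo}

Thus, on a new tree, the expected log-likelihood per vertex of the fitted model is within $\eps$ of that of the true model. This is the quantity that maximum likelihood aims to optimize. Taking $\eps$ as small as the theorem allows gives the rate $A\kappa|T_n|^{-1/C}$ in linear time. The rate is uniform over a nonparametric class, and its exponent depends on neither $\cX$ nor $\rho$.

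With independent trees we learn the whole joint law, and the lower bound on $q$ is no longer needed. The kernels may also depend on the generation. We say that a law on $\cY^{T_m}$ is given in \emph{sequential form}, for some ordering of the vertices, if a program computes the conditional law of each letter given the earlier ones.

\begin{theo}[Estimation from independent trees]\label{thm:iid}
Consider an HMT on $T_m$ with kernels $Q_k$ and $G_k$ at generation $k$. Let $N=|T_m|$, and let $\pi_k$ be the law of a hidden state of generation $k$. Assume that
\begin{equation}\label{eq:upper}
Q_k(x,dz)=q_k(x,z)\,\pi_k(dz)\quad\text{with}\quad q_k\le\kappa,\qquad 1\le k\le m,
\end{equation}
where $\kappa\ge1$. Fix any ordering of $T_m$. There is an algorithm which, from independent copies of $Y_{T_m}$, computes a law $\hat P$ in sequential form such that
\[
\E\|P_m-\hat P\|_{\TV}\le\eps\qquad\text{and}\qquad\E\bigl[\KL(P_m\,\|\,\hat P)\bigr]\le\eps.
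\]
The number of copies, the running time and the cost of each conditional law are at most $(NA\kappa/\eps)^C$.
\end{theo}

For a stationary chain on a finite set with positive invariant law $\pi$, condition \eqref{eq:upper} holds with $\kappa=1/\min_x\pi(x)$. In particular, $\kappa$ can be taken to be the number of states when $\pi$ is uniform. The transition and emission matrices may be singular and may contain zeros. One special case is the reconstruction problem with an unknown channel.

\begin{corol}[Learning the optimal root estimator]\label{cor:root}
Let $X$ be a stationary branching Markov chain on $T_m$ with $A$ states, an unknown transition matrix, and $\min_x\pi(x)\ge1/\kappa$. Suppose that we observe independent examples, each made of the root state and the leaf states. In time $(|T_m|A\kappa/\eps)^C$, one can learn an estimator of the root from the leaves whose expected error probability is within $\eps$ of the Bayes error.
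\end{corol}

This includes transition matrices having a power of rank one. For these, Koehler and Mossel \cite{KM} proved that low-degree polynomials fail, and that Gaussian kernel regression needs a superpolynomial number of examples.

\begin{remark}[On the difference with hidden Markov chains]
With $T_m$ replaced by a path, Theorem~\ref{thm:iid} would solve learning parity with noise in polynomial time, already for $A=2$ and $\kappa=4$. Indeed, in the construction of \cite{KMRRSS,MR}, the hidden state consists of a fresh uniform bit and a running parity. Its law is uniform on a subspace of $\mathbb F_2^2$, so \eqref{eq:upper} holds.

What the tree adds is that two sibling subtrees are independent and identically distributed given the state of their parent. Hence, for functions $f,f'$ of a subtree, the inner product of their conditional expectations given that hidden state is an observable quantity. We can therefore do Euclidean geometry with the messages of the upward recursion, without ever identifying a hidden state.
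\end{remark}

\begin{remark}[On the method of proof]
Each message is written as a combination of conditional expectations of finitely many test functions. The upward recursion is bilinear, so it squares the number of test functions at each generation, and the messages must be compressed. If each compression multiplied the error by a polynomial factor, the algorithm would only be quasi-polynomial. We avoid this by linearizing all the equations of a subtree around the messages already found and solving them together. The linearization error is quadratic, which absorbs the polynomial loss. When the linear system has no good solution, its residual supplies a new test function. An energy argument shows that this cannot happen often.

Several ingredients have precedents. Building tests from failures goes back to Angluin \cite{Ang}. Convex programs solved at evaluation time control the errors for sequences in \cite{LM,GLS}, and \cite{GLS} also enlarges its set of tests adaptively. In those works the recursion is linear and queries are available. The Gram structure of two conditionally independent views is used in contrastive learning \cite{HWGM}. The energy argument is the one behind matching pursuit \cite{MZ} and multicalibration \cite{HKRR}.
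\end{remark}

\begin{remark}[On the scope of the results]
We estimate the law of the observations, and the fitted law need not be an HMT. The kernels themselves are not identifiable under our assumptions, and we make no claim on the fluctuations of the MLE. The constant $C$ given by the proof is large. For finite $\cX$, we do not know whether $1/\min_x\pi(x)$ can always be replaced by $|\cX|$.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{sec:def} introduces latent tree processes, twin samples and upward messages. Section~\ref{sec:eval} constructs a procedure which either evaluates the likelihood accurately or reports a failure. Section~\ref{sec:learn} shows how to make failures rare. These three sections allow binary trees of any shape. Theorem~\ref{thm:iid} and Corollary~\ref{cor:root} are proved in Section~\ref{sec:iid}, and Theorem~\ref{thm:single} in Section~\ref{sec:single}.

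\section{Latent tree processes and notations}\label{sec:def}

\subsection{Notations for trees}

In Sections~\ref{sec:def}--\ref{sec:learn}, $S$ is a known finite tree with root $\partial$ and $N$ vertices. Each vertex $v$ is either a leaf or has two children $v0$ and $v1$. We write $\pa(v)$ for the parent of $v$, and $S(v)$ for the set made of $v$ and its descendants.

Each vertex has a finite alphabet $\cY_v$, and we set $\Omega_v=\prod_{w\in S(v)}\cY_w$. A function on $\Omega_v$ is also viewed as a function on $\Omega_u$ when $v\in S(u)$. We write $|\cdot|$ for Euclidean norms, $\|\cdot\|$ for $L^2$ norms, and $\|\cdot\|_{\HS}$ for Hilbert--Schmidt norms. Total variation distances take values in $[0,1]$. All densities are jointly measurable.

\subsection{Definition of latent tree processes and twin samples}

\begin{defin}[Latent tree process]
A pair $(X,Y)$ indexed by $S$ is a \emph{latent tree process} if $X$ has law $\pi_\partial(dx_\partial)\prod_{v\ne\partial}Q_v(x_{\pa(v)},dx_v)$ and, given $X$, the variables $Y_v\in\cY_v$ are independent with $\Prb(Y_v=a\mid X)=g_v(X_v,a)$.
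\end{defin}

Let $\pi_v$ be the law of $X_v$. We give the root a fictitious parent with a constant state, and set $Q_\partial(x,\cdot)=\pi_\partial$. For $I\subset S$, write $p(y_I)=\Prb(Y_I=y_I)$, with $p(y_\emptyset)=1$.

\begin{defin}[Twin sample]
A \emph{twin sample at $v$} is a pair $(Y',Y'')\in\Omega_v^2$ obtained as follows. Draw $x$ from $\pi_{\pa(v)}$. Then draw $Y'$ and $Y''$ independently from the law of $Y_{S(v)}$ given $X_{\pa(v)}=x$. The state $x$ is not revealed.
\end{defin}

A twin sample at the root is a pair of independent copies of $Y_S$.

\subsection{Basic assumption and upward messages}

The following assumption is in force until the end of Section~\ref{sec:learn}. Its lower bounds will be removed in Section~\ref{sec:iid}.

\begin{assumption}[Two-sided bounds]\label{ass}
There is a known $L\ge2$ such that, for all $v\in S$, we have $Q_v(x,dz)=q_v(x,z)\pi_v(dz)$ with $L^{-1}\le q_v\le L$, and $g_v\ge L^{-1}$.
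\end{assumption}

In particular $|\cY_v|\le L$. Let $H_v=L^2(\pi_{\pa(v)})$ and $K_v=L^2(\pi_v)$. Then $Q_v$ maps $K_v$ to $H_v$, and $H_{v0}=H_{v1}=K_v$. For $y\in\Omega_v$, define
\[
\beta_v(y)=\Prb(Y_{S(v)}=y\mid X_v=\cdot\,)\in K_v,\qquad
\nu_v(y)=Q_v\beta_v(y)\in H_v,\qquad p_v(y)=p(y).
\]
We call $\nu_v$ the \emph{message} of $v$, and we usually omit the argument $y$. Note that $\langle1,\nu_v\rangle=p_v$. For an internal vertex $v$ and $a\in\cY_v$, define the symmetric bilinear map
\[
B_v^a(h,h')=Q_v\bigl[g_v(\cdot,a)\,h\,h'\bigr],\qquad h,h'\in K_v.
\]
With $B_v=B_v^{y_v}$, the Markov property gives the upward recursion
\begin{equation}\label{eq:upward}
\nu_v=B_v(\nu_{v0},\nu_{v1}).
\end{equation}

\begin{lemma}[Elementary bounds]\label{lem:basic}
Let $u\in S$, $v\in S(u)$ and $y\in\Omega_u$.
\begin{enumerate}[label=(\roman*)]
\item We have $L^{-1}p_v\le\nu_v\le Lp_v$ and $p_u\le L\,p_v\,p(y_{S(u)\setminus S(v)})$.
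\item If $v$ is internal, then $L^{-2}p_{v0}p_{v1}\le p_v\le Lp_{v0}p_{v1}$. For every $v$, $\|\beta_v/p_v\|^2\le L^4$.
\item For $I\subset S(u)$, we have $p(y_{I\cup\{v\}})\ge L^{-1}p(y_I)$. If $w,w'$ are the two children of $v$, then $p(y_{S(u)\setminus S(w)})\ge L^{-2}p_{w'}\,p(y_{S(u)\setminus S(v)})$.
\item We have $\|Q_v\|_{\HS}^2\le L$. If $v$ is internal, then $|B_v(h,h')|\le L\|h\|\|h'\|$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the event that $Y$ agrees with $y$ on $S(u)\setminus S(v)$. The bounds on $q_v$ give the first part of (i). The second part follows since $p_u=\E[\one_F\,\nu_v(X_{\pa(v)})]$.

For (ii), write $p_v=\int g_v\nu_{v0}\nu_{v1}\,d\pi_v$. We have $L^{-2}p_{v0}\le g_v\nu_{v0}\le Lp_{v0}$ and $\int\nu_{v1}\,d\pi_v=p_{v1}$, which gives the first claim. Moreover $\beta_v\le L^2p_{v0}p_{v1}\le L^4p_v$ at an internal vertex, and $\beta_v\le1\le Lp_v$ at a leaf. Since $\beta_v/p_v$ has mean one, the second claim follows.

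The first part of (iii) follows from $g_v\ge L^{-1}$. For the second, use
\[
p(y_{S(u)\setminus S(w)})=\E[\one_F\,g_v(X_v,y_v)\,\nu_{w'}(X_v)].
\]
Finally, (iv) follows from $q_v^2\le Lq_v$ and the Cauchy--Schwarz inequality.
\end{proof}

The next lemma bounds the effect of errors in the linearized recursion. Thanks to positivity, the loss is not repeated at each generation.

\begin{lemma}[Stability of the linearized recursion]\label{lem:stable}
Fix $u\in S$ and $y\in\Omega_u$. Let $\xi_v,\theta_v\in H_v$, for $v\in S(u)$, satisfy $\xi_v=\theta_v$ at the leaves and
\[
\xi_v=B_v(\xi_{v0},\nu_{v1})+B_v(\nu_{v0},\xi_{v1})+\theta_v
\]
at the internal vertices. Then $\max_v\|\xi_v\|/p_v\le NL^6\max_v\|\theta_v\|/p_v$.
\end{lemma}

\begin{proof}
By linearity, it is enough to prove the bound with $L^6$ in place of $NL^6$ when a single $\theta_w$ is non-zero. Put $t=\|\theta_w\|/p_w$. Then $\xi_w=\theta_w$, and $\xi$ vanishes off the path from $w$ to $u$. If $w\ne u$, let $v$ be its parent and $w'$ its sibling. By Lemma~\ref{lem:basic}, pointwise,
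\[
|\xi_v|\le L^2t\,p_wp_{w'}\le L^4t\,p_v\le L^5t\,\nu_v.
\]
The bilinear maps $B$ preserve positivity. So, by \eqref{eq:upward}, the inequality $|\xi|\le L^5t\,\nu$ passes from $v$ to each of its ancestors in $S(u)$. We conclude with Lemma~\ref{lem:basic}(i).
\end{proof}

\section{Certified evaluation of the likelihood}\label{sec:eval}

We fix a relative accuracy $\tau>0$, a threshold $\delta$, an integer $J$ and a precision $\gamma$ such that
\begin{equation}\label{eq:param}
\tau\le\frac1{32N^2L^9},\qquad\delta=\frac{\tau}{8NL^8},\qquad J\ge\frac1\delta,\qquad\gamma=\frac1{(17NL^4J^3)^2}.
\end{equation}

\subsection{Dictionaries and Gram matrices}

For $f:\Omega_v\to\R$, set
\[
\Phi_vf=\sum_{y\in\Omega_v}f(y)\nu_v(y)=\E\bigl[f(Y_{S(v)})\mid X_{\pa(v)}=\cdot\,\bigr]\in H_v.
\]
If $(Y',Y'')$ is a twin sample at $v$, then
\begin{equation}\label{eq:gram}
\langle\Phi_vf,\Phi_vf'\rangle=\E[f(Y')f'(Y'')].
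\end{equation}

A \emph{dictionary} consists of a finite list $\cF_v$ of functions $\Omega_v\to[-1,1]$ for each $v$. We call these functions \emph{tests}. The first test of each list is the constant $1$. We extend $\cF_v$ to a list $\cD_v$ as follows. At a leaf, we append the indicators $\one_a$ of the letters $a\in\cY_v$. At an internal vertex, we append all the products
\[
(\one_a\otimes f\otimes f')(y)=\one_{\{y_v=a\}}\,f(y_{S(v0)})\,f'(y_{S(v1)}),\qquad a\in\cY_v,\ f\in\cF_{v0},\ f'\in\cF_{v1}.
\]
Entries of a list count as different indices even if they are equal as functions. We identify them with the basis vectors of $\R^{\cD_v}$, and view $\R^{\cF_v}$ as a subspace of $\R^{\cD_v}$.

Define $D_v:\R^{\cD_v}\to H_v$ by $D_vb=\sum_fb(f)\Phi_vf$. At a leaf, $D_v\one_{y_v}=\nu_v$. At an internal vertex, \eqref{eq:upward} gives
\begin{equation}\label{eq:product}
D_v(\one_a\otimes c\otimes c')=B_v^a(D_{v0}c,D_{v1}c'),\qquad c\in\R^{\cF_{v0}},\ c'\in\R^{\cF_{v1}}.
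\end{equation}
The operator $D_v$ is unknown, but by \eqref{eq:gram} the Gram matrix $\Gamma_v=D_v^*D_v$ can be estimated. We say that positive definite matrices $(\hat\Gamma_v)_{v\in S}$ are \emph{accurate} if, as quadratic forms,
\begin{equation}\label{eq:accurate}
\Gamma_v\preceq\hat\Gamma_v\preceq\Gamma_v+\gamma\,\mathrm{Id}\qquad\text{for all }v\in S.
\end{equation}

\subsection{The evaluation procedure}

The input is a configuration $y\in\Omega_\partial$ and a family of positive definite matrices $\hat\Gamma_v$ indexed by $\cD_v$. The procedure goes from the leaves to the root. It \emph{reaches} $u$ if it has succeeded at all strict descendants of $u$. Each success at a vertex $v$ produces a vector $\hat c_v\in\R^{\cF_v}$ and a number $\hat p_v>0$, which are never changed afterwards.

Suppose that $u$ is reached. For $v\in S(u)$, set $s_v=1$ if $v$ is a leaf, and $s_v=\hat p_{v0}\hat p_{v1}$ otherwise. For $c=(c_v)_{v\in S(u)}$ with $c_v\in\R^{\cF_v}$, define $b_v(c)\in\R^{\cD_v}$ by $b_v(c)=c_v-\one_{y_v}$ at a leaf, and otherwise by
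\begin{equation}\label{eq:b}
b_v(c)=c_v-\frac{s_{v0}s_{v1}}{s_v}\,\one_{y_v}\otimes\bigl(c_{v0}\otimes\hat c_{v1}+\hat c_{v0}\otimes c_{v1}-\hat c_{v0}\otimes\hat c_{v1}\bigr).
\end{equation}
Here $s_vD_vc_v$ is a candidate for $\nu_v$, and $b_v(c)$ encodes the residual of \eqref{eq:upward}, linearized at the earlier estimates. Each $b_v$ is affine. The procedure solves the least squares problem
\begin{equation}\label{eq:LS}
V_u=\min_c\ \sum_{v\in S(u)}\Bigl(b_v(c)^\top\hat\Gamma_v\,b_v(c)+J^{-2}|c_v|^2\Bigr),
\end{equation}
whose unique minimizer we denote by $c^*$. It then sets
\[
\hat c_u=c^*_u,\qquad\hat p_u=s_u\sum_{f\in\cF_u}\hat\Gamma_u(1,f)\,\hat c_u(f).
\]
It \emph{succeeds} at $u$ if $V_u\le\delta^2$ and $\hat p_u>0$, and it \emph{fails} at $u$ otherwise. The output is $\hat p(y)=\hat p_\partial$ if the procedure succeeds at the root, and the symbol $\bot$ if it does not.

Everything computed at $u$ depends on $y$ only through $y_{S(u)}$. Note also that the procedure never evaluates a test. It only uses the letters of $y$ and the matrices $\hat\Gamma_v$.

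\subsection{Accuracy of the procedure}

After a success at $v$, write $\hat\nu_v=s_vD_v\hat c_v$ and $d_v=\hat\nu_v-\nu_v$. Suppose that $u$ is reached. For any $c$, put $\xi_v=s_vD_vc_v-\nu_v$. At a leaf we have $s_vD_vb_v(c)=\xi_v$. At an internal vertex, \eqref{eq:product} gives
\[
s_vD_vb_v(c)=\nu_v+\xi_v-B_v(\nu_{v0}+\xi_{v0},\hat\nu_{v1})-B_v(\hat\nu_{v0},\nu_{v1}+\xi_{v1})+B_v(\hat\nu_{v0},\hat\nu_{v1}).
\]
By \eqref{eq:upward} and bilinearity, this becomes
\begin{equation}\label{eq:newton}
s_vD_vb_v(c)=\xi_v-B_v(\xi_{v0},\hat\nu_{v1})-B_v(\hat\nu_{v0},\xi_{v1})+B_v(d_{v0},d_{v1}).
\end{equation}
The last term is quadratic in the earlier errors. This is what allows the same accuracy $\tau$ at all vertices.

\begin{prop}[Accuracy upon success]\label{prop:sound}
Assume that the matrices are accurate and that the procedure reaches $u$. Then, for all $v\in S(u)$,
\begin{equation}\label{eq:scale}
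\frac{p_v}{2L}\le s_v\le2L^2p_v,\qquad\text{and}\quad s_v\ge\tfrac12p_{v0}p_{v1}\ \text{ if $v$ is internal.}
\end{equation}
If $V_u\le\delta^2$, then the procedure succeeds at $u$, and
\begin{equation}\label{eq:sound}
\|d_u\|\le\tau p_u,\qquad|\hat p_u-p_u|\le2\tau p_u,\qquad|\hat c_u|\le J.
\end{equation}
\end{prop}

\begin{proof}
By induction, \eqref{eq:sound} holds at all strict descendants of $u$. So $s_v/(p_{v0}p_{v1})\in[1/2,2]$ for internal $v\in S(u)$, and \eqref{eq:scale} follows from Lemma~\ref{lem:basic}(ii). At a leaf, it follows from $L^{-1}\le p_v\le1$.

Assume that $V_u\le\delta^2$. Then $|\hat c_u|\le J\delta\le J$, and $\|D_vb_v(c^*)\|\le\delta$ for all $v\in S(u)$. Take $c=c^*$ in \eqref{eq:newton}. The family $(\xi_v)$ satisfies the recursion of Lemma~\ref{lem:stable} with
\[
\theta_v=s_vD_vb_v(c^*)+B_v(\xi_{v0},d_{v1})+B_v(d_{v0},\xi_{v1})-B_v(d_{v0},d_{v1}),
\]
where only the first term is present at a leaf. Let $t=\max_v\|\xi_v\|/p_v$. By \eqref{eq:scale} and Lemma~\ref{lem:basic}(ii) and (iv),
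\[
\|\theta_v\|/p_v\le2L^2\delta+L^3(2\tau t+\tau^2).
\]
Lemma~\ref{lem:stable} and \eqref{eq:param} now give
\[
t\le2NL^8\delta+2NL^9\tau t+NL^9\tau^2\le\frac\tau4+\frac t2+\frac\tau4.
\]
Hence $t\le\tau$. Since $d_u=\xi_u$, this proves the first bound in \eqref{eq:sound}.

Finally, $\Phi_u1=1$, so $\langle1,\hat\nu_u\rangle=s_u\sum_f\Gamma_u(1,f)\hat c_u(f)$. This number is within $\tau p_u$ of $p_u$. By \eqref{eq:accurate}, it is within $s_u\gamma|\hat c_u|\le2L^2\gamma Jp_u\le\tau p_u$ of $\hat p_u$. This proves the second bound, and in particular $\hat p_u>0$.
\end{proof}

\section{Learning the dictionary}\label{sec:learn}

In this section we build a dictionary for which failures are rare, and obtain the following result.

\begin{theo}[Learning the likelihood from twin samples]\label{thm:twin}
Let Assumption~\ref{ass} hold and let $\tau,\alpha\in(0,1)$. There is an algorithm which uses independent twin samples at the vertices of $S$ and returns a program computing a function $\hat p:\Omega_\partial\to(0,\infty)\cup\{\bot\}$ with the following properties, for some event $\cA$ of probability at least $1-\alpha$.
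\begin{enumerate}[label=(\roman*)]
\item On $\cA$, we have $|\hat p(y)-p(y)|\le2\tau p(y)$ for every $y$ such that $\hat p(y)\ne\bot$.
\item We have $\E\bigl[\one_{\cA}\sum_yp(y)\one_{\{\hat p(y)=\bot\}}\bigr]\le\alpha$.
\end{enumerate}
The number of samples, the running time and the cost of evaluating $\hat p$ are polynomial in $N$, $L$, $1/\tau$ and $1/\alpha$.
\end{theo}

\subsection{The learning procedure}

Decrease $\tau$ if necessary so that it satisfies \eqref{eq:param}. Take $\delta$ and $\gamma$ as in \eqref{eq:param}, and set
\begin{equation}\label{eq:JR}
J=\Bigl\lceil\bigl(28N^3L^{16}/(\alpha\delta)\bigr)^2\Bigr\rceil,\qquad R=\bigl\lceil36NL^2J^4/(\alpha\gamma^2)\bigr\rceil.
\end{equation}

Given positive definite matrices $\hat\Gamma_v$, write their Cholesky factorizations as $\hat\Gamma_v=C_v^\top C_v$. Let $\cE_u\subset\Omega_u$ be the set of configurations on which the evaluation procedure reaches $u$ and finds $V_u>\delta^2$. For $y\in\cE_u$ and $v\in S(u)$, with $c^*$ the minimizer at $u$, define
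\[
z_{u,v}(y)=\frac{C_vb_v(c^*)}{\sqrt{V_u}},\qquad Z_{u,v}(y)=\frac{s_u}{s_v}\,z_{u,v}(y).
\]
These vectors lie in $\R^{\cD_v}$, and $|z_{u,v}|\le1$. Set $Z_{u,v}=0$ outside $\cE_u$. Let $\cI$ be the set of triples $(u,v,w)$ such that $v\in S(u)$, and $w$ is either $v$ or a child of $v$. Then $|\cI|\le3N^2$.

We start with $\cF_v=(1)$ for all $v$ and perform $J$ rounds. Each round has two steps.

\begin{enumerate}[label=(\alph*)]
\item \emph{Estimate the Gram matrices.} For each $v$, draw $R$ fresh twin samples and average the matrix $(f(Y')f'(Y''))_{f,f'\in\cD_v}$. Symmetrize it and add $\frac{2\gamma}3\mathrm{Id}$. Let $\hat\Gamma_v$ be the result if it is positive definite, and the identity otherwise.

\item \emph{Add one test.} Draw $(u,v,w)$ uniformly from $\cI$. Then draw independently an integer $k$ uniform on $\{0,\dots,N-1\}$, a standard Gaussian vector $\omega\in\R^{\cD_v}$, and a configuration $o$ distributed as $Y_{S(u)\setminus S(w)}$. Append to $\cF_w$ the function
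\begin{equation}\label{eq:test}
f(y')=\min\bigl(1,L^{k-6}|Z_{u,v}(y',o)|\bigr)\,\sign\bigl(\omega\cdot Z_{u,v}(y',o)\bigr),\qquad y'\in\Omega_w.
\end{equation}
\end{enumerate}

At the end, we choose one of the $J$ rounds uniformly at random. We return the evaluation procedure equipped with the matrices of that round.

\subsection{Construction of a comparison point}

The objects of this subsection are used only in the analysis. For each $w\in S$, we maintain a function $e_w:\Omega_w\to K_w$, initially equal to $\beta_w/p_w$. For its current value, put
\[
h_w(f)=\sum_{y\in\Omega_w}p_w(y)f(y)e_w(y)\in K_w.
\]
When a test $f$ is appended to $\cF_w$, we replace $e_w$ by $e_w-f\,h_w(f)$. We call $\|h_w(f)\|^2$, computed before the replacement, the \emph{gain} of the round.

\begin{lemma}[Energy bound and comparison coefficients]\label{lem:energy}
The sum of the gains of all rounds is at most $NL^4$. Moreover, at the start of each round, there are functions $\psi_w:\Omega_w\to\R^{\cF_w}$ such that
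\begin{equation}\label{eq:psi}
\nu_w=p_w\,(D_w\psi_w+Q_we_w)\qquad\text{and}\qquad\sum_{w\in S}\sum_{y\in\Omega_w}p_w(y)|\psi_w(y)|^2\le J.
\end{equation}
\end{lemma}

\begin{proof}
The energy $\sum_w\sum_yp_w(y)\|e_w(y)\|^2$ is initially at most $NL^4$, by Lemma~\ref{lem:basic}(ii). Appending $f$ to $\cF_w$ lowers it by $(2-\sum_yp_wf^2)\|h_w(f)\|^2$. This is at least the gain, since $|f|\le1$. The first claim follows.

Let $f_1,\dots,f_j$ be the tests appended so far to $\cF_w$. On $L^2(p_w)$, the operator $\Pi_i\varphi=\varphi-f_i\sum_yp_wf_i\varphi$ is a contraction. It acts on $K_w$-valued functions by the same formula, and $e_w=\Pi_j\cdots\Pi_1(\beta_w/p_w)$. Put $\psi_{w,i}=\Pi_j\cdots\Pi_{i+1}f_i$, which has norm at most one in $L^2(p_w)$. The identity
\[
\mathrm{Id}-\Pi_j\cdots\Pi_1=\sum_{i=1}^j\Pi_j\cdots\Pi_{i+1}(\mathrm{Id}-\Pi_i)
\]
gives
\[
\frac{\beta_w}{p_w}-e_w=\sum_{i=1}^j\psi_{w,i}\sum_{y\in\Omega_w}f_i(y)\beta_w(y).
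\]
Apply $Q_w$, and let $\psi_w=(0,\psi_{w,1},\dots,\psi_{w,j})$. This proves the identity in \eqref{eq:psi}. The bound holds because at most $J$ tests are appended in total.
\end{proof}

\subsection{Bound on the failure probability}

The next proposition says that frequent failures force a large expected gain. The residuals $e_w$ need not be small. The proof only uses their correlation with the test \eqref{eq:test}.

\begin{prop}[Failures force a gain]\label{prop:gain}
Consider a round in which step (a) produces accurate matrices. Let $\Delta$ be the conditional expectation of its gain, given everything that precedes step (b). Then the evaluation procedure of this round satisfies
\[
\sum_yp(y)\one_{\{\hat p(y)=\bot\}}\le\frac{4L}\delta\Bigl(\frac{10NL^3}{\sqrt J}+6N^{5/2}L^{13}\sqrt\Delta\Bigr).
\]
\end{prop}

\begin{proof}
Put $U_v=D_vC_v^{-1}$. By \eqref{eq:accurate}, this is a contraction from $\R^{\cD_v}$ to $H_v$.

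\medskip
\textbf{Step 1: A pointwise inequality on $\cE_u$.}
Fix $u$ and $y\in\cE_u$. For $v\in S(u)$, set $c_v^\circ=(p_v/s_v)\psi_v$. Write $b_v^*=b_v(c^*)$ and $b_v^\circ=b_v(c^\circ)$. The map $c\mapsto(C_vb_v(c),c_v/J)_v$ is affine, and $c^*$ minimizes its norm. Its value at $c^*$ is therefore orthogonal to the difference of any two of its values. Hence
\begin{equation}\label{eq:normal}
V_u=\sum_{v\in S(u)}\bigl(b_v^{*\top}\hat\Gamma_vb_v^\circ+J^{-2}c_v^*\cdot c_v^\circ\bigr).
\end{equation}
The matrix $\hat\Gamma_v-\Gamma_v$ is positive semidefinite, and it is bounded by both $\hat\Gamma_v$ and $\gamma\,\mathrm{Id}$. Split $\hat\Gamma_v=\Gamma_v+(\hat\Gamma_v-\Gamma_v)$ in \eqref{eq:normal}, use the Cauchy--Schwarz inequality, and divide by $\sqrt{V_u}$. We get
\begin{equation}\label{eq:dual}
\delta<\sqrt{V_u}\le\sum_v\langle U_vz_{u,v},D_vb_v^\circ\rangle+\sqrt\gamma\sum_v|b_v^\circ|+\frac{|c^\circ|}J.
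\end{equation}

By \eqref{eq:scale}, the factor $s_{v0}s_{v1}/s_v$ in \eqref{eq:b} is at most $8L^4$. Since $|\hat c_{v0}|,|\hat c_{v1}|\le J$, we have $|b_v^\circ|\le17L^4J^2(1+|c^\circ|)$. By the choice of $\gamma$, the last two terms of \eqref{eq:dual} add up to at most $(1+2|c^\circ|)/J$.

For the first term, apply \eqref{eq:newton} with $c=c^\circ$. By \eqref{eq:psi}, we have $\xi_v=-p_vQ_ve_v$. The quadratic terms contribute at most
\[
\sum_{v\text{ internal}}\frac{\|B_v(d_{v0},d_{v1})\|}{s_v}\le2NL\tau^2\le\frac\delta2,
\]
by Proposition~\ref{prop:sound}, Lemma~\ref{lem:basic}(iv) and \eqref{eq:param}. To write the other terms, define operators $M_{v,w}:K_w\to H_v$ by
\[
M_{v,v}=-Q_v,\qquad M_{v,w}=B_v(Q_w\,\cdot\,,\hat\nu_{w'})\quad\text{if $w,w'$ are the two children of $v$.}
\]
In the second case, set $M_{v,w}=0$ when the procedure does not succeed at $w'$. In both cases, $M_{v,w}$ does not depend on $y_{S(w)}$. We have proved that, on $\cE_u$,
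\begin{equation}\label{eq:pointwise}
\frac\delta2\le\frac{1+2|c^\circ|}J+\sum_{(v,w):\,(u,v,w)\in\cI}\frac{p_w}{s_v}\,\langle U_vz_{u,v},M_{v,w}e_w\rangle.
\end{equation}

\medskip
\textbf{Step 2: Summation over the failures.}
Multiply \eqref{eq:pointwise} by $s_u(y)$ and sum over $y\in\cE_u$. By \eqref{eq:scale}, the left side becomes at least $\frac\delta{4L}p_u(\cE_u)$. Also $|c_v^\circ|\le2L|\psi_v|$. So, by \eqref{eq:psi} and the Cauchy--Schwarz inequality,
\[
\sum_{y\in\cE_u}s_u\,\frac{1+2|c^\circ|}J\le\frac{2L^2}J\bigl(1+4L\sqrt J\bigr)\le\frac{10L^3}{\sqrt J}.
\]
By Proposition~\ref{prop:sound}, the output is $\bot$ only if $y_{S(u)}\in\cE_u$ for some $u$. Summing over $u$, we obtain
\begin{equation}\label{eq:sum}
\frac\delta{4L}\sum_yp(y)\one_{\{\hat p(y)=\bot\}}\le\frac{10NL^3}{\sqrt J}+\sum_{(u,v,w)\in\cI}\ \sum_o\Sigma_{u,v,w}(o),
\end{equation}
where $o$ ranges over the configurations on $S(u)\setminus S(w)$, and
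\[
\Sigma_{u,v,w}(o)=\sum_{y'\in\Omega_w}p_w(y')\,\bigl\langle U_vZ_{u,v}(y',o),\,M_{v,w}e_w(y')\bigr\rangle.
\]

\medskip
\textbf{Step 3: Comparison with the gain.}
Fix $(u,v,w)$ and $o$. The number $\bar p=p(y_{S(u)\setminus S(v)})$ is determined by $o$, and it lies in $[L^{-(N-1)},1]$ by Lemma~\ref{lem:basic}(iii). Let $k=k(o)\in\{0,\dots,N-1\}$ satisfy $L^{-1}<L^k\bar p\le1$. On $\cE_u$, \eqref{eq:scale} and Lemma~\ref{lem:basic}(i) give
\[
|Z_{u,v}|\le s_u/s_v\le4L^3p_u/p_v\le L^6\bar p.
\]
For this value of $k$, the truncation at $1$ in \eqref{eq:test} therefore has no effect. Let $f_\omega$ be the corresponding test, and let $\mu=\sqrt{2/\pi}\ge1/2$. For every vector $Z$, we have $|Z|\,\E_\omega[\sign(\omega\cdot Z)\,\omega]=\mu Z$. Thus
\[
Z_{u,v}(y',o)=\mu^{-1}L^{6-k}\,\E_\omega[f_\omega(y')\,\omega],
\]
and consequently
\[
\Sigma_{u,v,w}(o)=\mu^{-1}L^{6-k}\,\E_\omega\bigl\langle M_{v,w}^*U_v\omega,\,h_w(f_\omega)\bigr\rangle.
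\]
Since $U_v$ is a contraction, $\E_\omega\|M_{v,w}^*U_v\omega\|^2\le\|M_{v,w}\|_{\HS}^2$. Using $L^{-k}<L\bar p$, we get
\begin{equation}\label{eq:HS}
\Sigma_{u,v,w}(o)\le2L^7\,\bar p\,\|M_{v,w}\|_{\HS}\,\bigl(\E_\omega\|h_w(f_\omega)\|^2\bigr)^{1/2}.
\end{equation}
No dimension appears in this bound, neither that of $H_v$ nor that of $\R^{\cD_v}$.

We claim that $\bar p\,\|M_{v,w}\|_{\HS}\le L^6p(o)$. If $w=v$, then $\bar p=p(o)$ and $\|M_{v,v}\|_{\HS}\le\sqrt L$. Otherwise we may assume that the procedure succeeds at the sibling $w'$. Then $\|\hat\nu_{w'}\|\le(L+\tau)p_{w'}\le L^2p_{w'}$, and Lemma~\ref{lem:basic}(iv) gives
\[
\|M_{v,w}\|_{\HS}\le L\,\|\hat\nu_{w'}\|\,\|Q_w\|_{\HS}\le L^4p_{w'}.
\]
Since $\bar p\,p_{w'}\le L^2p(o)$ by Lemma~\ref{lem:basic}(iii), the claim follows.

Let $\Delta_{u,v,w}$ be the expected gain when step (b) selects the triple $(u,v,w)$. Step (b) draws $o$ with probability $p(o)$, and it draws the integer $k(o)$ with probability $1/N$. By \eqref{eq:HS}, the claim and Jensen's inequality,
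\[
\sum_o\Sigma_{u,v,w}(o)\le2L^{13}\sqrt{N\Delta_{u,v,w}}.
\]
Finally, $\Delta$ is the average of $\Delta_{u,v,w}$ over $\cI$. The double sum in \eqref{eq:sum} is thus at most $2L^{13}|\cI|\sqrt{N\Delta}\le6N^{5/2}L^{13}\sqrt\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twin}}

In step (a) of any round, $|\cF_v|\le J$ and $|\cD_v|\le2LJ^2$. Condition on the earlier rounds. By \eqref{eq:gram}, each entry of the symmetrized empirical matrix is an unbiased estimator of the corresponding entry of $\Gamma_v$, with variance at most $1/R$. By Markov's inequality and \eqref{eq:JR}, all $N$ matrices have Frobenius error at most $\gamma/3$ with probability at least $1-\alpha$. In that case the matrices $\hat\Gamma_v$ are positive definite and accurate.

Let $\cA$ be the event that the matrices of the returned round are accurate. Then $\Prb(\cA)\ge1-\alpha$, and (i) follows from Proposition~\ref{prop:sound}.

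Let $\Delta_t$ be the conditional expected gain of round $t$. Lemma~\ref{lem:energy} does not require accuracy, so $\sum_{t\le J}\E\Delta_t\le NL^4$. Hence $J^{-1}\sum_t\E\sqrt{\Delta_t}\le L^2\sqrt{N/J}$. Averaging Proposition~\ref{prop:gain} over the rounds, we bound the expectation in (ii) by
\[
\frac{4L}{\delta\sqrt J}\bigl(10NL^3+6N^3L^{15}\bigr)\le\frac{28N^3L^{16}}{\delta\sqrt J}\le\alpha.
\]

It remains to bound the cost. The numbers $J$ and $R$ are polynomial in $N$, $L$, $1/\tau$ and $1/\alpha$. One run of the evaluation procedure solves at most $N$ least squares problems of polynomial size. A test \eqref{eq:test} is stored as the tuple $(u,v,w,k,\omega,o)$ together with the matrices of its round. Evaluating it takes one run of the evaluation procedure, and that run calls no other test. Hence each of the $J$ rounds has polynomial cost. \qed

\section{Estimation from independent trees}\label{sec:iid}

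We now prove Theorem~\ref{thm:iid}. For two laws $P,P'$ on a finite set with $P'>0$, put
\[
D_+(P\,\|\,P')=\sum_yP(y)\max\Bigl(0,\log\frac{P(y)}{P'(y)}\Bigr).
\]
For $s\ge t>0$, we have $s-t\le s\log(s/t)\le(s-t)(1+\log(s/t))$. It follows that $D_+$ dominates both $\KL(P\,\|\,P')$ and $\|P-P'\|_{\TV}$, and that
\begin{equation}\label{eq:Dplus}
D_+(P\,\|\,P')\le\bigl(1-\log\min_yP'(y)\bigr)\,\|P-P'\|_{\TV}.
\end{equation}
Theorem~\ref{thm:iid} is therefore contained in the next proposition. Set
\begin{equation}\label{eq:eta}
\eta=\frac{\eps^2}{576N^4A\kappa},\qquad L=\frac{A\kappa}\eta.
\end{equation}

\begin{prop}[Learning the joint law]\label{prop:iid}
In the setting of Theorem~\ref{thm:iid}, and with the costs stated there, one can compute a law $\hat P$ in sequential form such that $\E D_+(P_m\,\|\,\hat P)\le\eps$. Whatever the data, $\min_y\hat P(y)\ge(2L)^{-N}$.
\end{prop}

\begin{proof}
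\textbf{Step 1: Creating the lower bounds.}
Take independent copies $(X^{(v)},Y^{(v)})$, $v\in T_m$, of the HMT. Mark the root, and mark each other vertex independently with probability $\eta$. Let $v^\bullet$ be the closest marked ancestor of $v$, possibly $v$ itself. Put $\tilde X_v=X_v^{(v^\bullet)}$. Let $\tilde Y_v$ be $Y_v^{(v^\bullet)}$, replaced independently with probability $\eta$ by a uniform letter. The process $\tilde Y$ can be built from observed data alone.

Given the marks, the state $\tilde X_v$ of a marked vertex of generation $k$ is drawn afresh from $\pi_k$, and that of an unmarked vertex is drawn from $Q_k(\tilde X_{\pa(v)},\cdot)$. So $(\tilde X,\tilde Y)$ is an HMT with the same marginals $\pi_k$ and with transition densities $(1-\eta)q_k+\eta\in[\eta,\kappa]$. Its emission probabilities are at least $\eta/A$. It thus satisfies Assumption~\ref{ass} with the constant $L$ of \eqref{eq:eta}. Let $\tilde P$ be the law of $\tilde Y$. Since $\tilde Y=Y^{(\partial)}$ with probability at least $1-2N\eta$,
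\begin{equation}\label{eq:smooth}
\|P_m-\tilde P\|_{\TV}\le2N\eta.
\end{equation}

\medskip
\textbf{Step 2: Learning the marginals.}
Let $v_1,\dots,v_N$ be the given ordering, and write $y_{1:j}=(y_{v_1},\dots,y_{v_j})$. For each $j$, erase the observations at $v_{j+1},\dots,v_N$ by giving these vertices a one-letter alphabet. The result is a latent tree process which satisfies Assumption~\ref{ass} and has likelihood $\tilde P(y_{1:j})$.

We can produce twin samples of this process. At the root, we use two independent copies. Let $v\ne\partial$, with sibling $v'$. The kernels of $(\tilde X,\tilde Y)$ depend only on the generation. Hence the restrictions of $\tilde Y$ to the subtrees of $v$ and $v'$ are independent and identically distributed given $\tilde X_{\pa(v)}$. Translate the second subtree onto the first, and erase in both the positions that are erased in the subtree of $v$. This gives a twin sample at $v$.

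Apply Theorem~\ref{thm:twin} with $\tau=\eta$ and $\alpha=\eta/L$. We obtain a function $\hat p_j$ on $\cY^j$ and an event $\cA_j$.

\medskip
\textbf{Step 3: Definition of the conditional laws.}
Given $y_{1:j-1}$, set
\[
\hat P(a\mid y_{1:j-1})=\frac{\hat p_j(y_{1:j-1},a)}{\sum_{a'\in\cY}\hat p_j(y_{1:j-1},a')},\qquad a\in\cY,
\]
provided that none of the $A$ values is $\bot$ and all the ratios are at least $1/(2L)$. Otherwise use the uniform law on $\cY$. This defines $\hat P$ in sequential form, with $\hat P\ge(2L)^{-N}$.

By Lemma~\ref{lem:basic}(iii), $\tilde P(a\mid y_{1:j-1})\ge1/L$. Suppose that $\cA_j$ holds and that none of the $A$ values is $\bot$. Then each ratio is at least $(1-4\eta)\tilde P(a\mid y_{1:j-1})\ge1/(2L)$. So the ratios are used, and the two conditional laws are within $4\eta$ in total variation. Moreover, the $\tilde P$-probability of the prefixes $y_{1:j-1}$ for which some value is $\bot$ is at most
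\[
L\sum_{y_{1:j}}\tilde P(y_{1:j})\one_{\{\hat p_j(y_{1:j})=\bot\}}.
\]
Coupling the letters one after the other, we find
\[
\E\|\tilde P-\hat P\|_{\TV}\le N(4\eta+\alpha+L\alpha)\le6N\eta.
\]
With \eqref{eq:Dplus} and \eqref{eq:smooth}, this gives
\[
\E D_+(P_m\,\|\,\hat P)\le8N\eta\bigl(1+N\log(2L)\bigr)\le24N^2\eta\sqrt L=\eps.
\]
All costs are polynomial in $N$, $A$, $\kappa$ and $1/\eps$ by Theorem~\ref{thm:twin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:root}]
Let $G_k$ reveal the state for $k\in\{0,m\}$ and emit a fixed letter otherwise. Apply Theorem~\ref{thm:iid} with accuracy $\eps/2$ and an ordering in which the root comes last. Estimate the root by its most likely value under $\hat P$ given the other letters. This rule is optimal under $\hat P$. The error probabilities of any rule under $P_m$ and $\hat P$ differ by at most $\|P_m-\hat P\|_{\TV}$. Its excess error under $P_m$ is therefore at most $2\|P_m-\hat P\|_{\TV}$.
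\end{proof}

\section{Extension to a single tree}\label{sec:single}

A tree of polynomial size may be much shallower than the mixing time of $Q$, so we cannot rely on an ergodic theorem. We condition instead on one generation of hidden states. Write $T(v,m)$ for the set of descendants of $v$ at distance at most $m$, including $v$. We identify it with $T_m$ and call it a \emph{block}.

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $m$ be the smallest integer with $2^m\ge(2+\log(A\kappa))/\eps$, and let $N=|T_m|$. We use the algorithm of Proposition~\ref{prop:iid} on $T_m$ with accuracy $1/\kappa$. Let $M$ be the number of copies that it needs, and let $L$ be the corresponding constant in \eqref{eq:eta}. The numbers $N$, $M$ and $L$ are polynomial in $A\kappa/\eps$. Put $\ell=n-m-1$. If $C$ is large enough, the assumption on $|T_n|$ gives
\begin{equation}\label{eq:large}
2^\ell\ge\kappa M^2N\log(2L).
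\end{equation}

\medskip
\textbf{Step 1: Learning the law of a block.}
Draw $u_1,\dots,u_M$ independently and uniformly from generation $\ell$. Run the algorithm on the observations in the blocks $T(u_i0,m)$, and let $\hat P$ be its output.

Condition on the hidden states of generation $\ell$. Let $\bar\pi$ be the average of the measures $Q(X_u,\cdot)$ over this generation. Let $\bar P$ be the law of $Y_{T_m}$ for the HMT with initial law $\bar\pi$. By \eqref{eq:doeblin}, $\bar\pi Q^k\ge\sigma^-\lambda$, and so
\begin{equation}\label{eq:dom}
Q(x,\cdot)\le\kappa\,\bar\pi Q^k\qquad\text{for all }x\in\cX\text{ and }k\ge0.
\end{equation}
Thus this HMT satisfies \eqref{eq:upper}.

Blocks below distinct vertices $u_i$ are conditionally independent. If we drew a fresh block each time a vertex is repeated, the input would consist of $M$ independent samples from $\bar P$. A repetition has probability at most $M^22^{-\ell}$, and $D_+(\bar P\,\|\,\hat P)\le N\log(2L)$ always. By \eqref{eq:large}, still conditionally,
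\begin{equation}\label{eq:block}
\E D_+(\bar P\,\|\,\hat P)\le\frac1\kappa+M^22^{-\ell}N\log(2L)\le\frac2\kappa.
\end{equation}

\medskip
\textbf{Step 2: Assembling the blocks.}
Let $r\ge n$ and $b=2^{r-m}$. The tree $T_r$ consists of the $b$ blocks rooted in generation $r-m$ and of $b-1$ other vertices. With $v$ ranging over generation $r-m$, define
\[
\hat P_r(y)=A^{-(b-1)}\prod_v\hat P(y_{T(v,m)}).
\]
This law can be evaluated and sampled at the stated cost.

In the true model, the blocks are independent given the hidden states of generation $r-m-1$. By \eqref{eq:dom} with $k=0$, the conditional law of each block is at most $\kappa\bar P$. Hence
\[
P_r(y)\le\kappa^b\prod_v\bar P(y_{T(v,m)}),
\]
and the marginal of $P_r$ on each block is at most $\kappa\bar P$. It follows that
\begin{align*}
\KL(P_r\,\|\,\hat P_r)&\le b\log(A\kappa)+\sum_v\sum_yP_r(y)\log\frac{\bar P(y_{T(v,m)})}{\hat P(y_{T(v,m)})}\\
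&\le b\bigl(\log(A\kappa)+\kappa D_+(\bar P\,\|\,\hat P)\bigr).
\end{align*}
By \eqref{eq:block}, the expectation of the right side is at most $b\,(2+\log(A\kappa))\le\eps2^r\le\eps|T_r|$.
\end{proof}

\begin{remark}[Transition matrices with zeros]
Let $Q$ be any irreducible aperiodic matrix on a finite set, with invariant law $\pi$, and take $\kappa\ge2/\min_x\pi(x)$. The proof above used \eqref{eq:doeblin} only through \eqref{eq:dom}, which now holds on the event $\{\bar\pi\ge\pi/2\}$. By the law of large numbers for branching Markov chains \cite{G}, the empirical law of generation $\ell$ converges in probability to $\pi$. So this event has probability tending to one. On its complement, $\KL(P_r\,\|\,\hat P_r)\le|T_r|\log(2L)$. Therefore Theorem~\ref{thm:single} holds with $2\eps$ in place of $\eps$, and with the same running time, for all $n$ beyond a threshold depending on $Q$, $A$, $\kappa$ and $\eps$.
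\end{remark}

\begin{remark}[Continuous observations]\label{rem:continuous}
Suppose that $\cY=[0,1]^d$, and that each $G(x,\cdot)$ has a density whose logarithm is $\Lambda$-Lipschitz for the supremum norm, with $\Lambda\ge2$. Divide $\cY$ into $A=\lceil\Lambda/\eps\rceil^d$ equal cubes. Apply Theorem~\ref{thm:single} to the labels of the cubes, and spread each letter uniformly over its cube. On each cube, an emission density is at most $e^\eps$ times its average. This adds at most $\eps|T_r|$ to the divergence, so the expected loss per vertex is at most $2\eps$. The running time is polynomial for fixed $d$.
\end{remark}

\end{document}
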